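\documentclass[a4paper]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amsthm,amsfonts,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[pdfborder={0 0 0},linktoc=all]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{ques}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
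\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\arm}{\mathrm{arm}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\jet}{j}
\DeclareMathOperator{\dist}{dist}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\Norm}{\lVert}{\rVert}

\title{Percolation for zeros of Gaussian fields in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the zero set of a centered stationary Gaussian field from $\R^n$ to $\R^r$ almost surely has an unbounded connected component whenever its dimension $n-r$ is at least~$2$. The field is only assumed to be $\cC^2$, with a non-degenerate $1$-jet and a covariance that decays like some power of the distance, however small. No symmetry, positivity or independence of the coordinates is needed, so the result covers Berry's monochromatic waves and the Bargmann--Fock field in every codimension. The unbounded components carry a positive fraction of the volume, and they survive small perturbations of the field. A finite-volume version yields macroscopic components for Kostlan complete intersections and for common zeros of random spherical harmonics.
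\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the large-scale connectivity of the zero set of a Gaussian field $f:\R^n\to\R^r$. The local statistics of this random submanifold are now understood in every dimension and codimension. Its volume has finite moments, by the work of Ancona--Letendre~\cite{AL} and Gass--Stecconi~\cite{GS}, and it obeys a law of large numbers and a central limit theorem~\cite{AGLS}. These results do not tell how the volume is shared between the connected components, nor whether any component is unbounded. For hypersurfaces, that question is approached through the excursion sets $\{f\geq \ell\}$, which depend monotonically on $f$ and $\ell$. When $r\geq 2$ the zero set bounds no excursion set, and this approach is not available. We answer the question in all codimensions, for zero sets of dimension at least $2$. We state the result first for stationary fields, then in finite volume.

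\subsection{Unbounded components for stationary fields}

Let $f:\R^n\to\R^r$ be a centered Gaussian field of class $\cC^2$ and let $Z=f^{-1}(0)$. Following~\cite[Def.~1.4]{AL}, we call $f$ \emph{$1$-non-degenerate} if its $1$-jet $\jet_1(f,x)=(f(x),D_xf)$ is a non-degenerate Gaussian vector for every $x$. In this case $Z$ is almost surely a submanifold of dimension $n-r$; see~\cite[Prop.~6.10]{AL}. We write $Z_\infty$ for the union of its unbounded components.

Throughout the paper $\Norm{\cdot}$ is a Euclidean or operator norm, $\abs{\cdot}$ is the sup-norm of $\R^n$, and $Q(x,\rho)=x+[-\rho,\rho]^n$. Distances and diameters in $\R^n$ refer to $\abs{\cdot}$. The norm $\Norm{g}_{\cC^k}$ is the supremum of the $\Norm{D^j_xg}$, over $j\leq k$ and over $x$ in the domain.

\begin{thm}[Percolation of zero sets]
\label{thm: main}
Let $r\geq 1$ and $n\geq r+2$. Let $f:\R^n\to\R^r$ be a centered stationary Gaussian field which is $\cC^2$ and $1$-non-degenerate. Assume that there exists $a>0$ such that $\Cov(f(0),f(x))=O(\abs{x}^{-a})$ as $\abs{x}\to+\infty$. Then $Z$ almost surely has an unbounded connected component. More precisely, there exist $\epsilon,c,\rho_0>0$ with the following properties.
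\begin{enumerate}
\item Almost surely, for every $g\in\cC^2(\R^n,\R^r)$ such that $\Norm{g}_{\cC^1}\leq\epsilon$, the zero set of $f+g$ has an unbounded component. In particular, so do all the level sets $f^{-1}(v)$ with $\Norm{v}\leq\epsilon$.
\item For all $\rho\geq\rho_0$ we have $\P\big(Z_\infty\cap Q(0,\rho)=\emptyset\big)\leq \exp(-\rho^c)$.
\end{enumerate}
\end{thm}

\begin{rem}
The condition $n-r\geq2$ cannot be replaced by $n-r\geq 1$, since the nodal lines of the planar Bargmann--Fock field are almost surely bounded~\cite{Ale}. The hypotheses pass to linear subspaces, so any given subspace of dimension $r+2$ almost surely contains an unbounded path of zeros.
\end{rem}

\begin{ex}
Theorem~\ref{thm: main} applies when the coordinates of $f$ are independent copies of one of the following fields.
\begin{itemize}
\item The Berry field, or monochromatic random wave, whose spectral measure is uniform on $\Sph^{n-1}$. It is $1$-non-degenerate~\cite[Ex.~1.7]{AL}, and its covariance oscillates and decays like $\abs{x}^{-(n-1)/2}$. For instance, the vortex sheets of the complex Berry field in $\R^4$ percolate.
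\item The Bargmann--Fock field, with covariance $\exp(-\frac12\Norm{x}^2)$.
\item The Cauchy field, with covariance $(1+\Norm{x}^2)^{-a/2}$, for any $a>0$.
\end{itemize}
The theorem also allows anisotropic fields and correlated coordinates.
\end{ex}

Together with the moment bounds of~\cite{AL}, this shows that the bounded components never account for all of the volume.

\begin{cor}[Volume of the unbounded components]
\label{cor: volume}
Under the hypotheses of Theorem~\ref{thm: main}, there exists $\gamma_\infty\in(0,+\infty)$ such that
\[
(2R)^{-n}\Vol_{n-r}\big(Z_\infty\cap Q(0,R)\big)\xrightarrow[R\to+\infty]{}\gamma_\infty,
\]
almost surely and in $L^2$.
\end{cor}

Let us review earlier work, beginning with hypersurfaces. In the plane, Alexander~\cite{Ale} proved that nodal lines are bounded for positively correlated fields, and Beffara--Gayet~\cite{BG} obtained crossing estimates. Muirhead--Rivera--Vanneuville~\cite{MRV} located the phase transition of excursion sets without any positivity assumption. The result closest to ours is due to Duminil-Copin, Rivera, Rodriguez and Vanneuville~\cite{DRRV}. For $r=1$ and $n\geq3$, they prove that $Z$ has an unbounded component if $f$ is the convolution of a white noise with a radial, non-negative and rapidly decaying kernel. This includes the Bargmann--Fock field. They also find such a component inside a thick slab, which we do not. They record as a conjecture of Sarnak that the level sets of the Berry field percolate at all levels close to $0$ when $n\geq3$. This was proved for large $n$ by Rivera~\cite{Riv}, and it is contained in the case $r=1$ of Theorem~\ref{thm: main}. See also~\cite{Mui} for the existence of a phase transition for the Berry field, \cite{Sev} for uniqueness results, and~\cite{BMW} for the link between percolation and the volume of bounded components.

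The main point of Theorem~\ref{thm: main} is that it holds in every codimension. For $r\geq2$ we know of no earlier result of this kind. The case that has received the most attention is that of curves in $\R^3$, through simulations of optical vortices~\cite{ODFP} and through the discrete model of Sheffield--Yadin~\cite{SY}. Our theorem leaves this case open, and it does not address uniqueness.

\begin{ques}
Does $Z$ have an unbounded component if $n=r+1\geq3$ and the coordinates of $f$ are independent Berry fields? In the setting of Theorem~\ref{thm: main}, is $Z_\infty$ connected?
\end{ques}

\subsection{Macroscopic components in finite volume}

Stationarity plays a minor role in the proof. We only need uniform bounds in a large cube.

\begin{dfn}[Admissible fields]
\label{def: admissible}
Let $\Lambda\geq1$, $a\in(0,1]$ and $R\geq3$. A centered Gaussian field $f:Q(0,3R)\to\R^r$ of class $\cC^2$ is \emph{$(\Lambda,a)$-admissible} if:
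\begin{enumerate}
\item[(A1)] $\E\Norm{f}_{\cC^2(Q(x,3))}\leq\Lambda$ for every cube $Q(x,3)\subset Q(0,3R)$;
\item[(A2)] $\Var(\jet_1(f,x))\geq\Lambda^{-1}\Id$ for all $x$;
\item[(A3)] $\Norm{\Cov(f(x),f(y))}\leq\Lambda(1+\abs{x-y})^{-a}$ for all $x$ and $y$.
\end{enumerate}
\end{dfn}

\begin{thm}[Macroscopic components]
\label{thm: finite}
Let $r\geq1$, $n\geq r+2$, $\Lambda\geq1$ and $a\in(0,1]$. There exist $c,\rho_0>0$ with the following property. For all $R\geq\rho\geq\rho_0$ and every $(\Lambda,a)$-admissible field $f:Q(0,3R)\to\R^r$, there is a deterministic point $z\in Q(0,2R)$ such that, with probability at least $1-\exp(-\rho^c)$, the set $f^{-1}(0)$ contains a path of diameter at least $cR$ starting in $Q(z,\rho)$.
\end{thm}

We apply this to two models on the sphere $\Sph^n$. In the first one, $Z_\lambda$ is the common zero set of $r$ independent Kostlan polynomials of degree $d$, that is, Gaussian fields with covariance $\langle p,q\rangle^d$, and $\lambda=\sqrt d$. This is the standard model of a random real complete intersection. In the second one, $Z_\lambda$ is the common zero set of $r$ independent Gaussian spherical harmonics of degree $\lambda$.

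\begin{cor}[Random submanifolds of the sphere]
\label{cor: sphere}
Let $n\geq r+2$. In both models there exist $c,C>0$ such that the union $Z_\lambda^*$ of the components of $Z_\lambda$ of diameter at least $c$ satisfies the following for all $\lambda\geq C$.
\begin{enumerate}
\item For all $p\in\Sph^n$ and $\rho\in[C,\lambda]$, we have $\P\big(\dist(p,Z^*_\lambda)>\rho/\lambda\big)\leq\exp(-\rho^c)$.
\item We have $\E\Vol_{n-r}(Z^*_\lambda)\geq c\,\E\Vol_{n-r}(Z_\lambda)$.
\end{enumerate}
\end{cor}

\subsection{Ideas of the proof}

The central object is a \emph{comb}. By this we mean a lattice walk of length $M$, together with at least $\alpha M$ disjoint long paths of approximate zeros that start next to the walk. The density $\alpha>0$ is a fixed constant. The proof has two halves.

First, in a cube of size $R$, a comb with $M\approx\sqrt R$ and with teeth of length of order $R$ exists with a probability that is at least polynomial in $1/R$. Indeed, if there is no comb, Menger's theorem shows that $Z$ can be cut into small pieces by removing a sparse set of holes. If combs were very unlikely, this would hold simultaneously for all the fields $\sum_j\theta_jf^{(j)}$ with $\theta\in\Sph^r$, where the $f^{(j)}$ are independent copies of $f$. A Borsuk--Ulam argument forbids this. One of the $n-r$ dimensions of $Z$ is spent on going around the holes, which is why we need $n-r\geq2$.

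Second, a polynomially unlikely comb can be traded for a likely one. By Gaussian isoperimetry, a typical sample differs from a sample containing the comb by a Cameron--Martin function of moderate norm. Such a function is small outside a few cells, so it destroys only a few teeth. We then keep a piece of the walk of length $\sqrt M$, whose position is fixed at a cost polynomial in $M$, and we repeat. The walk shrinks to a bounded size, while the teeth keep their length. This descent takes the place of the sharp threshold and renormalization arguments that are usual in percolation.

Several ingredients have antecedents. Combining Gaussian isoperimetry with the stability of zero sets outside a few cells is an idea of Nazarov--Sodin~\cite{NS}. The topological step belongs to the theory of Urysohn width and of its behavior in families; see~\cite{Gro,BB}. Topological obstructions were used in~\cite{SY} to produce long random curves, and surfaces that avoid a sparse set of holes appear in~\cite{DDGHS}.

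\subsection{Organization of the paper}

Section~\ref{sec: notation} fixes notation and Section~\ref{sec: estimates} contains the Gaussian estimates. The descent is carried out in Section~\ref{sec: descent}. Section~\ref{sec: topology} is purely topological and can be read on its own. We prove in Section~\ref{sec: combs} that combs exist, and we derive the results stated above in Section~\ref{sec: proofs}.

\section{Notation: sites, walks and singular sites}
\label{sec: notation}

Until the end of Section~\ref{sec: combs}, we fix $n\geq r+2$ and a $(\Lambda,a)$-admissible field $f$ on $Q(0,3R)$. Unless otherwise stated, constants and thresholds depend only on $n$, $r$, $\Lambda$ and $a$. They never depend on $R$ or on $f$. We set
\begin{equation}
\label{eq: exponents}
A=2n^2\qquad\text{and}\qquad b=\frac{a}{30n}.
\end{equation}

\begin{dfn}[Sites and walks]
A \emph{site} is a point of $\cS=\Z^n\cap Q(0,2R)$. A \emph{walk} is a finite sequence of sites in which consecutive terms are at distance at most $1$. Its \emph{length} is its number of terms.
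\end{dfn}

We regard $f$ as a Gaussian vector in the separable Banach space $\B=\cC^1(Q(0,2R+2),\R^r)$. For $u\in\B$ and $z\in\cS$, we let $\Norm{u}_z=\Norm{u}_{\cC^1(Q(z,2))}$. If $P:\R^n\to\R^r$ is linear, we let $\sigma(P)=\min_{\Norm{v}=1}\Norm{P^*v}$. This quantity is $1$-Lipschitz in $P$. If it is positive, then $P^+=P^*(PP^*)^{-1}$ is a right inverse of $P$, of norm $1/\sigma(P)$.

\begin{dfn}[Singular sites]
For $u\in\B$ and $z\in\cS$, we set
\[
\kappa_z(u)=\min\left(\frac1{\max(1,\Norm{u}_z)}\,,\ \min_{x\in Q(z,2)}\max\big(\Norm{u(x)},\sigma(D_xu)\big)\right).
\]
We say that $z$ is \emph{$t$-singular} for $u$ if $\kappa_z(u)\leq t$.
\end{dfn}

Thus a site is singular if, near this site, either $u$ is large or $u$ is close to having a degenerate zero. For all $u,h\in\B$ we have
\begin{equation}
\label{eq: kappa Lipschitz}
\abs{\kappa_z(u+h)-\kappa_z(u)}\leq\Norm{h}_z.
\end{equation}

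\section{Estimates for admissible fields}
\label{sec: estimates}

We collect here the Gaussian estimates that we need. By Fernique's theorem and (A1), every moment of $\Norm{f}_{\cC^2(Q(z,3))}$ is bounded uniformly in $z\in\cS$. We first extend the decay (A3) to jets.

\begin{lem}[Decay of correlations for jets]
\label{lem: jets}
For all $x,y\in Q(0,2R+2)$ we have
\[
\Norm{\Cov(\jet_1(f,x),\jet_1(f,y))}\leq C(1+\abs{x-y})^{-a/3}.
\]
\end{lem}

\begin{proof}
Let $s=(1+\abs{x-y})^{-a/3}$. Replace each first derivative by a difference quotient of step~$s$. By (A1), derivatives and quotients are bounded in $L^2$, and they differ by $O(s)$ in $L^2$. By (A3), the covariances obtained after this replacement are $O\big(s^{-2}(1+\abs{x-y})^{-a}\big)=O(s)$.
\end{proof}

\subsection{Cameron--Martin perturbations}

Let $\cH\subset\B$ be the Cameron--Martin space of $f$. Its closed unit ball $\mathcal K$ is compact in $\B$, and $\abs{\mu(h)}\leq\Norm{h}_\cH\Var(\mu(f))^{1/2}$ for all $h\in\cH$ and $\mu\in\B^*$. Let $\Phi$ be the standard normal distribution function. The Gaussian isoperimetric inequality~\cite{Bor} states that
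\[
\P(f\in E+\tau\mathcal K)\geq\Phi\big(\Phi^{-1}(\P(f\in E))+\tau\big)
\]
for every closed $E\subset\B$ and every $\tau>0$. Since $\Phi(-s)\leq e^{-s^2/2}$ for $s\geq0$, it implies that
\begin{equation}
\label{eq: Borell}
\P(f\in E)\geq e^{-\tau^2/8}\quad\Longrightarrow\quad\P(f\in E+\tau\mathcal K)\geq1-e^{-\tau^2/8}.
\end{equation}

\begin{lem}[Cameron--Martin functions are large at few sites]
\label{lem: CM}
For all $h\in\cH$ and $\epsilon>0$,
\[
\#\{z\in\cS\mid\Norm{h}_z>\epsilon\}\leq C\big(\Norm{h}_\cH/\epsilon\big)^{6n/a}.
\]
\end{lem}

\begin{proof}
Let $I$ be this set of sites and let $N=\#I$. For each $z\in I$, choose $x_z\in Q(z,2)$ and a linear form $\mu_z$ of norm $1$ on the space of $1$-jets such that $\mu_z(\jet_1(h,x_z))>\epsilon$. Let $\mu(u)=\sum_{z\in I}\mu_z(\jet_1(u,x_z))$. Lemma~\ref{lem: jets} gives
\[
\Var(\mu(f))\leq C\sum_{z,z'\in I}(1+\abs{z-z'})^{-a/3}\leq C'N^{2-a/(3n)}.
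\]
Hence $N^2\epsilon^2\leq\mu(h)^2\leq C'\Norm{h}_\cH^2N^{2-a/(3n)}$, and the result follows.
\end{proof}

\subsection{A Bulinskaya lemma at several sites}

\begin{lem}[Distant sites are rarely all singular]
\label{lem: Bulinskaya}
For each $k\geq1$ there exist $d_k,C_k>0$ such that the following holds. If $z_1,\dots,z_k$ are sites at mutual distance at least $d_k$, then for all $t\in(0,1)$,
\[
\P\big(z_1,\dots,z_k\text{ are all $t$-singular for }f\big)\leq C_k\,t^{k/2}.
\]
\end{lem}

\begin{proof}
Let $T=t^{-1/(2n(r+1))}$, so that $1<T<1/t$. By Markov's inequality with a high moment, we may assume that $\Norm{f}_{\cC^2(Q(z_i,3))}\leq T$ for all $i$, at the cost of an event of probability $O(t^{k/2})$. If $z_i$ is then $t$-singular, there exists $x\in Q(z_i,2)$ such that $\Norm{f(x)}\leq t$ and $\sigma(D_xf)\leq t$. Fix a set of $O((T/t)^n)$ points of $Q(z_i,2)$ which is $(t/T)$-dense for the Euclidean distance. At one of these points, the $1$-jet of $f$ belongs to
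\[
\Sigma=\{(v,P)\mid\Norm{v}\leq2t,\ \Norm{P}\leq T,\ \sigma(P)\leq2t\}.
\]
If $\sigma(P)\leq2t$, then some row of $P$ lies within distance $2\sqrt r\,t$ of the span of the $r-1$ other rows. By Fubini's theorem, the Lebesgue measure of $\Sigma$ is therefore $O(t^r\cdot T^{nr}t^{n-r+1})=O(T^{nr}t^{n+1})$.

By (A2) and Lemma~\ref{lem: jets}, if $d_k$ is large enough then, for any points $y_i\in Q(z_i,2)$, the variance of $(\jet_1(f,y_i))_{1\leq i\leq k}$ is at least $(2\Lambda)^{-1}\Id$. The density of this vector is thus bounded by a constant depending on $k$. Summing over the possible choices of $(y_i)$ gives the bound $O\big((T^{n(r+1)}t)^k\big)=O(t^{k/2})$.
\end{proof}

\section{Descent along walks}
\label{sec: descent}

In this section we show that a structure with positive density along a long walk can be localized and made likely, provided that it is not too unlikely to begin with. We will use this twice, so we give an abstract statement.

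\subsection{Weights and amplification}

\begin{dfn}[Weights]
\label{def: weight}
Let $B\geq1$. A \emph{weight with constant $B$} is a function $W(u,\gamma,t)\in\N$ of $u\in\B$, of a walk $\gamma$ and of a tolerance $t\geq0$, which is upper semi-continuous in $u$ and satisfies:
\begin{enumerate}
\item[(W1)] if $\gamma$ is the concatenation of $\gamma_1$ and $\gamma_2$, then $W(u,\gamma,t)\leq W(u,\gamma_1,t)+W(u,\gamma_2,t)$;
\item[(W2)] for all $h\in\B$ and $\epsilon\geq0$, we have $W(u+h,\gamma,t+\epsilon)\geq W(u,\gamma,t)-B\,\#\{z\in\cS\mid\Norm{h}_z>\epsilon\}$.
\end{enumerate}
We denote by $E(z,M,\alpha,t)\subset\B$ the closed set of those $u$ such that $W(u,\gamma,t)\geq\alpha M$ for some walk $\gamma$ of length at most $M$ starting at $z$.
\end{dfn}

Taking $h=0$ in (W2) shows that $W$ is non-decreasing in $t$.

\begin{lem}[Amplification]
\label{lem: amplification}
Let $W$ be a weight with constant $B$, and let $M$ be large enough in terms of $B$. If $\P(f\in E(z,M,\alpha,t))\geq M^{-A}$, then
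\[
\P\big(f\in E(z,M,\alpha-M^{-1/2},t+M^{-b})\big)\geq1-\exp(-M^{2b}/8).
\]
\end{lem}

\begin{proof}
We apply~\eqref{eq: Borell} with $\tau=M^b$, which is allowed for large $M$. With the stated probability, we can write $f=u+h$ with $u\in E(z,M,\alpha,t)$ and $\Norm{h}_\cH\leq M^b$. By Lemma~\ref{lem: CM} and~\eqref{eq: exponents}, the number of sites at which $\Norm{h}_{z'}>M^{-b}$ is at most $CM^{12nb/a}=CM^{2/5}$. If $M$ is large then $BCM^{2/5}\leq M^{1/2}$, and we conclude by (W2).
\end{proof}

\begin{prop}[Descent]
\label{prop: descent}
Let $B\geq1$ and $\alpha\in(0,1]$. There exists $m_*$, depending also on $B$ and $\alpha$, such that the following holds for every weight with constant $B$, all integers $M\geq m\geq m_*$ and all $t\geq0$. If $\P(f\in E(z,M,\alpha,t))\geq M^{-A}$ for some site $z$, then there exist an integer $m'\in[m,m^2]$ and a site $z'$ such that
\[
\P\big(f\in E(z',m',\alpha/2,t+2m^{-b})\big)\geq1-\exp(-m^{2b}/8).
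\]
\end{prop}

\begin{proof}
Let $M_0=M$, and let $M_{j+1}=\lceil\sqrt{M_j}\,\rceil$ as long as $M_j>m^2$. The last term $m'=M_k$ belongs to $[m,m^2]$. For $0\leq j\leq k+1$, we set
\[
\alpha_j=\alpha-3\sum_{i<j}M_i^{-1/2}\qquad\text{and}\qquad t_j=t+\sum_{i<j}M_i^{-b}.
\]
Since $M_j>(M_{j+1}-1)^2$, these sums are dominated by their last term. If $m_*$ is large enough, we thus have $\alpha_{k+1}\geq\alpha/2$ and $t_{k+1}\leq t+2m^{-b}$.

We prove by induction on $j\leq k$ that there is a site $z_j$ such that $\P(f\in E(z_j,M_j,\alpha_j,t_j))\geq M_j^{-A}$. For $j=0$ this is our assumption. Suppose that it holds for some $j<k$. By Lemma~\ref{lem: amplification}, with probability at least $1/2$ there is a walk starting at $z_j$, of length at most $M_j$, whose weight with tolerance $t_{j+1}$ is at least $\beta M_j$, where $\beta=\alpha_j-M_j^{-1/2}\in(0,1]$. We split it into at most $M_{j+1}$ walks of length at most $M_{j+1}$. By (W1), one of them has weight at least
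\[
\beta\frac{M_j}{M_{j+1}}\geq\beta\frac{(M_{j+1}-1)^2}{M_{j+1}}\geq\beta M_{j+1}-2\geq\alpha_{j+1}M_{j+1}.
\]
This walk starts in $Q(z_j,M_j)$. Hence there is a deterministic site $z_{j+1}$ such that
\[
\P\big(f\in E(z_{j+1},M_{j+1},\alpha_{j+1},t_{j+1})\big)\geq\tfrac12(2M_j+1)^{-n}\geq M_{j+1}^{-A},
\]
where we used that $M_j\leq M_{j+1}^2$, that $A\geq2n+1$ and that $m_*$ is large. This completes the induction. We conclude by applying Lemma~\ref{lem: amplification} once more, at scale $M_k$.
\end{proof}

\subsection{Singular sites are sparse along walks}

Let $W_\sing(u,\gamma,t)$ be the number of distinct sites of $\gamma$ that are $t$-singular for $u$. By~\eqref{eq: kappa Lipschitz}, this is a weight with constant $1$. We write $E_\sing$ for the corresponding sets.

\begin{prop}[Sparsity of singular sites]
\label{prop: singular}
Let $\alpha\in(0,1]$. There exists $\delta\in(0,1)$, depending also on $\alpha$, such that $\P(f\in E_\sing(z,M,\alpha,\delta))<M^{-A}$ for all $z\in\cS$ and all large enough $M$.
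\end{prop}

\begin{proof}
Fix an integer $k\geq(4n+2)/b$, then an integer $l$ such that $\alpha l/4\geq k(2d_k+1)^n$. Let $m\geq\max(m_*,l)$ be a large integer, to be chosen below, and let $\delta=m^{-b}$. Assume that the conclusion fails for some $z$ and some $M\geq m$. By Proposition~\ref{prop: descent}, there exist $m'\in[m,m^2]$ and $z'\in\cS$ such that $f\in E_\sing(z',m',\alpha/2,3\delta)$ with probability at least $1/2$.

On this event, we split the corresponding walk into at most $2m'/l$ walks of length at most~$l$. One of them contains at least $\alpha l/4$ distinct $3\delta$-singular sites. Among those we can greedily select $k$ sites at mutual distance at least $d_k$. These $k$ sites lie in $Q(z',m^2)$ and within distance $l$ of one another, which leaves $O(m^{2n})$ possibilities. By Lemma~\ref{lem: Bulinskaya}, the probability of our event is $O(m^{2n-bk/2})=O(m^{-1})$. This is a contradiction if $m$ is large enough.
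\end{proof}

\section{Odd families of zero sets}
\label{sec: topology}

This section contains the topological part of the argument. We consider a continuous map $F:\Sph^r\times Q(0,R)\to\R^r$ which is odd in its first variable. The set $Z_\theta=\{x\mid F(\theta,x)=0\}$ then depends only on the class of $\theta$ in $\RP^r$. We show that the sets $Z_\theta$ cannot all be cut into small pieces by small holes.

\begin{prop}[Odd families cannot be cut]
\label{prop: topology}
Let $n\geq r+2$, let $J\geq1$ be an integer and let $\ell>0$. Let $(V_i)$ be a finite open cover of $\RP^r$, each member of which meets at most $J$ members, itself included. For each $i$, let $D_i\subset\R^n$ be a finite union of closed cubes, and let $D_i^+$ be the union of the $D_j$ such that $V_j\cap V_i\neq\emptyset$. Assume that, for all $i$:
\begin{enumerate}
\item the connected components of $D_i^+$ have diameter at most $\ell$;
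\item for all $\theta\in V_i$, the connected subsets of $Z_\theta\setminus D_i$ have diameter at most $\ell$.
\end{enumerate}
Then $\ell\geq R/(7J)$.
\end{prop}

\begin{proof}
We write $x=(x',x_n)\in\R^{n-1}\times\R$ and $Q=Q(0,R)$.

\paragraph{Step 1: Hypersurfaces that avoid almost all the holes.}
For each $i$ and each component $K$ of $D_i^+$, we choose a real number $c_{i,K}$ such that $\abs{c_{i,K}-x_n}\leq2\ell$ for all $x\in K$. The allowed values form an interval with non-empty interior, so we can require all these numbers to be algebraically independent over $\mathbb Q$. By Tietze's theorem, there is a continuous $\psi_i:\R^n\to\R$ which equals $c_{i,K}$ on each $K$ and satisfies $\abs{\psi_i(x)-x_n}\leq2\ell$ everywhere. Let $(\chi_i)$ be a partition of unity subordinate to $(V_i)$ and let
\[
\psi(\theta,x)=\sum_i\chi_i(\theta)\psi_i(x),\qquad Y_\theta=\{x\in Z_\theta\mid\psi(\theta,x)=0\}.
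\]

Fix $\theta$, and an index $i$ such that $\theta\in V_i$. The set $I=\{j\mid\chi_j(\theta)>0\}$ has $q$ elements, with $1\leq q\leq J$, and $D_i\subset D_j^+$ for all $j\in I$. Let $y_1,\dots,y_q\in D_i$ be at mutual distance larger than $\ell$. For each $j\in I$, they lie in distinct components of $D_j^+$. So the entries of the $q\times q$ matrix $(\psi_j(y_k))$ are algebraically independent, and this matrix is invertible. Hence $\psi(\theta,\cdot)$ cannot vanish at all the $y_k$. Taking a maximal separated subset, we see that $Y_\theta\cap D_i$ is covered by at most $J-1$ cubes of the form $Q(y,\ell)$.

\paragraph{Step 2: The components of $Y_\theta$ are small.}
We claim that they have diameter less than $6J\ell$. If not, there exist a component $\Gamma$ and $y_0\in\Gamma$ such that $\phi:x\mapsto\abs{x-y_0}$ takes all the values in $[0,6J\ell]$ on $\Gamma$. Split this interval into $2J$ closed intervals of length $3\ell$. The image under $\phi$ of a cube $Q(y,\ell)$ meets at most two of them. By Step~1, one of them, say $[s,s+3\ell]$, is disjoint from $\phi(Y_\theta\cap D_i)$. Since $\Gamma$ is compact and connected, the cut wire theorem~\cite[Thm.~5.2]{Nad} provides a connected subset of $\Gamma\cap\phi^{-1}([s,s+3\ell])$ on which $\phi$ takes both values $s$ and $s+3\ell$. This subset avoids $D_i$ and has diameter at least $3\ell$, which contradicts the second assumption.

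\paragraph{Step 3: Pushing the family into a polyhedron of dimension $r$.}
Let $\cY\subset\RP^r\times Q$ be the compact set of pairs $(\theta,x)$ with $x\in Y_\theta$. In a compact metric space, each component is the intersection of its open and closed neighborhoods. By Step~2, each $Y_\theta$ is therefore covered by finitely many pairwise disjoint open sets of diameter less than $6J\ell$. By compactness, the same sets cover $Y_{\theta'}$ for all $\theta'$ near $\theta$. Now $\RP^r$ has covering dimension $r$. So it has a finite open cover $(U_\beta)$ of multiplicity at most $r+1$ such that, for each $\beta$, a single finite family $(O_{\beta,k})_k$ of disjoint non-empty open sets of diameter less than $6J\ell$ covers all the $Y_\theta$ with $\theta\in U_\beta$.

The sets $U_\beta\times O_{\beta,k}$ cover $\cY$ with multiplicity at most $r+1$. Let $(\chi_{\beta,k})$ be a subordinate partition of unity on $\cY$, choose points $p_{\beta,k}\in O_{\beta,k}$, and define
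\[
\Xi=\sum_{\beta,k}\chi_{\beta,k}\,p'_{\beta,k}:\cY\to\R^{n-1}.
\]
We have $\abs{\Xi(\theta,x)-x'}\leq6J\ell$. Moreover $\Xi(\cY)$ lies in a finite union of simplices of dimension at most $r$. Since $r<n-1$, there exists $w\in\R^{n-1}\setminus\Xi(\cY)$ with $\abs{w}\leq\ell$. By Tietze's theorem, we extend $\Xi$ continuously to $\RP^r\times Q$, keeping the bound on $\abs{\Xi(\theta,x)-x'}$.

\paragraph{Step 4: Counting zeros modulo $2$.}
Let $G=(\Xi-w,\psi):\RP^r\times Q\to\R^n$, so that $\abs{G(\theta,x)-x}\leq7J\ell$. The pair $(F,G)$ is a section of a vector bundle of rank $r+n$ over $\RP^r\times Q$, namely the sum of $r$ copies of the tautological line bundle and of a trivial bundle of rank $n$. This section has no zero, because a zero would be a point of $\cY$ at which $\Xi=w$.

Assume that $7J\ell<R$, and write $\theta=(\theta_0,\dots,\theta_r)$. The affine homotopy from $(F,G)$ to the section $(\theta,x)\mapsto(\theta_1,\dots,\theta_r,x)$ does not vanish on the boundary $\RP^r\times\partial Q$. The latter section has exactly one zero, which is transverse. This contradicts the invariance of the number of zeros modulo $2$ under such homotopies; see~\cite[Chap.~5]{Hir}.
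\end{proof}

\section{Existence of combs}
\label{sec: combs}

We now define combs and bound their probability from below. Let us first choose the constants. We equip $\RP^r$ with the distance $\min(\Norm{\theta-\theta'},\Norm{\theta+\theta'})$. By a volume argument applied to maximal separated sets, there is an integer $J$, depending only on $r$, with the following property: for every $s\in(0,1)$, the space $\RP^r$ is covered by at most $Js^{-r}$ open balls of radius $s$, each of which meets at most $J$ of these balls. We set
\[
\alpha=\frac1{2J(9^n+1)},
\]
we let $\delta$ be given by Proposition~\ref{prop: singular} for this $\alpha$, and we let $\eta=\delta/10$. We fix a mesh $\omega>0$ such that $1/\omega\in\N$ and $\omega\leq\eta\delta/(2\sqrt n)$. None of these constants depends on $R$. Finally, we set
\[
M=\lceil\sqrt R\,\rceil\qquad\text{and}\qquad L=\Big\lfloor\frac R{50J}\Big\rfloor,
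\]
and we assume that $R$ is so large that $M\leq L$.

\subsection{Open paths and arms}

For $x\in\R^n$, let $[x]$ be the point of $\Z^n$ such that $x-[x]\in[-\frac12,\frac12)^n$. A \emph{vertex} is a point $x\in\omega\Z^n$ such that $[x]\in\cS$. A \emph{lattice path} is a self-avoiding nearest-neighbor path of vertices.

\begin{dfn}[Open vertices and arms]
Let $u\in\B$ and $t\geq0$. A vertex $x$ is \emph{$t$-open} for $u$ if
\[
\kappa_{[x]}(u)\geq\delta-t\qquad\text{and}\qquad\Norm{u(x)}\leq\eta+t.
\]
A lattice path is \emph{$t$-open} if all its vertices are. An \emph{arm} is a lattice path whose endpoints are at distance at least $L$. We denote by $W_\arm(u,\gamma,t)$ the largest number of pairwise disjoint $t$-open arms that start at vertices $x$ such that $[x]$ is a site of $\gamma$.
\end{dfn}

By~\eqref{eq: kappa Lipschitz}, if $x$ is $t$-open for $u$ and $\Norm{h}_{[x]}\leq\epsilon$, then $x$ is $(t+\epsilon)$-open for $u+h$. Each site corresponds to $\omega^{-n}$ vertices, so it is visited by at most $\omega^{-n}$ members of a disjoint family of arms. It follows that $W_\arm$ is a weight with constant $B=\omega^{-n}$. We write $E_\arm$ for the corresponding sets. They are the events that a comb exists.

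\begin{lem}[Open paths follow the zero set]
\label{lem: lifting}
Let $u$ be of class $\cC^2$. Every lattice path which is $\eta$-open for $u$, seen as a polygonal curve, stays at distance at most $1$ from a continuous curve in $u^{-1}(0)$ with the same parametrization.
\end{lem}

\begin{proof}
Let $y$ be a point of an edge of the path, let $x$ be an endpoint of this edge and let $z=[x]$. Then $y\in Q(z,1)$ and $\kappa_z(u)\geq\delta/2$. In particular $\Norm{u}_z\leq2/\delta$, so that $\Norm{u(y)}\leq2\eta+2\omega/\delta\leq3\eta$. Consider the differential equation
\[
y_0=y,\qquad\dot y_s=-(D_{y_s}u)^+u(y),
\]
whose right-hand side is $\cC^1$ wherever $Du$ is surjective. Along a solution we have $u(y_s)=(1-s)u(y)$. As long as $s\leq1$ and $y_s\in Q(z,2)$, we get $\Norm{u(y_s)}\leq3\eta<\delta/2$. This forces $\sigma(D_{y_s}u)\geq\delta/2$, hence $\Norm{\dot y_s}\leq6\eta/\delta<1$. So the solution exists up to time $1$, with $\abs{y_1-y}<1$ and $u(y_1)=0$. The equation does not involve $z$, and $y_1$ depends continuously on $y$.
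\end{proof}

\subsection{Cutting the zero set in the absence of combs}

We say that $u\in\B$ is \emph{tame} if it belongs to none of the sets $E_\sing(z,M,\alpha,\delta)$ and $E_\arm(z,M,\alpha,0)$, where $z\in\cS$.

\begin{lem}[Sparse cutsets]
\label{lem: cutting}
If $u$ is tame, there exists $\cD(u)\subset\cS$ such that:
\begin{enumerate}
\item every walk of length at most $M$ visits fewer than $M/(2J)$ distinct sites of $\cD(u)$;
\item every connected subset of $\{x\in Q(0,R)\mid\Norm{u(x)}\leq\eta/2\}$ which is disjoint from the set $D(u)=\bigcup_{z\in\cD(u)}Q(z,1)$ has diameter at most $6L$.
\end{enumerate}
\end{lem}

\begin{proof}
For each $w\in L\Z^n\cap Q(0,R+L)$, consider the graph of the $0$-open vertices in $Q(w,3L)$. Let $X_w$ be a set of vertices of minimal cardinality that meets every path of this graph from $Q(w,L)$ to $\partial Q(w,3L)$. By Menger's theorem, there are $\#X_w$ disjoint such paths, each containing exactly one vertex of $X_w$. The endpoints of such a path are at distance at least $2L$, so one of them is at distance at least $L$ from that vertex. Thus the vertices of $X_w$ are the starting points of pairwise disjoint $0$-open arms.

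Let $\cD(u)$ consist of the $\delta$-singular sites and of the sites $[x]$ with $x\in\bigcup_wX_w$. Let $\gamma$ be a walk of length at most $M$. Since $u$ is tame, $\gamma$ visits fewer than $\alpha M$ distinct $\delta$-singular sites, and for each $w$ it visits fewer than $\alpha M$ distinct sites $[x]$ with $x\in X_w$. Only those $w$ within distance $4L$ of the first site of $\gamma$ contribute, and there are at most $9^n$ of them. The first claim follows from the choice of $\alpha$.

Let $K$ be a non-empty connected set as in the second claim. Consider the closed elementary cubes of $\omega\Z^n$ that meet $K$, and let $\Gamma$ be the set of their vertices. Then $\Gamma$ is connected in the nearest-neighbor graph. Each $x\in\Gamma$ is at distance at most $\omega$ from some $y\in K$. Then $y\in Q([x],1)$, so that $[x]\notin\cD(u)$. Therefore $\kappa_{[x]}(u)>\delta$ and
\[
\Norm{u(x)}\leq\frac\eta2+\frac{\sqrt n\,\omega}\delta\leq\eta.
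\]
So $\Gamma$ consists of $0$-open vertices and is disjoint from all the $X_w$. It meets some $Q(w,L)$, hence it cannot reach $\partial Q(w,3L)$. We conclude that $K\subset Q(w,3L)$.
\end{proof}

\subsection{Combs are at most polynomially unlikely}

\begin{prop}[Existence of combs]
\label{prop: combs}
If $R$ is large enough, there is a site $z$ such that
\[
\P\big(f\in E_\arm(z,M,\alpha,0)\big)\geq M^{-A}.
\]
\end{prop}

\begin{proof}
Assume the contrary. By Proposition~\ref{prop: singular} and a union bound over the sites, the probability that $f$ is not tame is $O(R^nM^{-A})=O(R^{n-n^2})$.

\paragraph{Step 1: An odd family of tame fields.}
Let $f^{(0)},\dots,f^{(r)}$ be independent copies of $f$. For $\theta\in\Sph^r$, the field $f_\theta=\sum_j\theta_jf^{(j)}$ has the same law as $f$, and $f_{-\theta}=-f_\theta$. Let $s=\eta/(2R^{n+1})$. We cover $\RP^r$ by $O(R^{(n+1)r})$ open balls $V_i$ of radius $s$, each meeting at most $J$ of them. Let $\theta^i\in\Sph^r$ represent the center of $V_i$. Since $r\leq n-2$, the probability that some $f_{\theta^i}$ is not tame is
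\[
O\big(R^{(n+1)(n-2)+n-n^2}\big)=O(R^{-2}).
\]
By (A1) and Markov's inequality, we also have $\sum_j\sup_{Q(0,R)}\Norm{f^{(j)}}\leq R^{n+1}$ outside an event of probability $O(R^{-1})$. For large $R$ we can therefore fix a sample for which this bound holds and all the $f_{\theta^i}$ are tame.

\paragraph{Step 2: Applying the topological obstruction.}
We check the hypotheses of Proposition~\ref{prop: topology} for $F(\theta,x)=f_\theta(x)$, $D_i=D(f_{\theta^i})$ and $\ell=6L$. If $\theta\in V_i$ then $\Norm{f_{\theta^i}}\leq sR^{n+1}=\eta/2$ on $Z_\theta$. So the second hypothesis follows from Lemma~\ref{lem: cutting}.

The set $D_i^+$ is the union of the cubes $Q(z,1)$, where $z$ ranges over a union $\cD^+$ of at most $J$ sets $\cD(f_{\theta^j})$. Suppose that one of its components has diameter larger than $M$. Then there is a sequence of $\lceil M/2\rceil$ distinct sites of $\cD^+$ in which consecutive terms are at distance at most $2$. Inserting intermediate sites, we obtain a walk of length at most $M$ that visits at least $M/2$ distinct sites of $\cD^+$. This contradicts the first claim of Lemma~\ref{lem: cutting}. Since $M\leq6L$, the first hypothesis holds as well.

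Proposition~\ref{prop: topology} now gives $6L\geq R/(7J)$, which is absurd because $L\leq R/(50J)$.
\end{proof}

Combining this with the descent gives the estimate from which all our results follow.

\begin{prop}[Arms are likely]
\label{prop: arms}
There exists $\rho_0$ such that, for all $R\geq\rho\geq\rho_0$, there is a site $z$ with the following property. With probability at least $1-\exp(-\rho^{b/2})$, there exists an arm which is $(\eta/2)$-open for $f$ and starts in $Q(z,\rho-1)$.
\end{prop}

\begin{proof}
Let $m=\lfloor\sqrt{\rho/2}\rfloor$, so that $m\leq M$. We choose $\rho_0$ so large that Proposition~\ref{prop: combs} applies, that $m\geq m_*$ for $B=\omega^{-n}$, that $2m^{-b}\leq\eta/2$ and that $m^{2b}/8\geq\rho^{b/2}$. By Propositions~\ref{prop: combs} and~\ref{prop: descent}, there exist $m'\leq\rho/2$ and a site $z$ such that $f\in E_\arm(z,m',\alpha/2,\eta/2)$ with the required probability. On this event, at least one $(\eta/2)$-open arm starts in $Q(z,m')\subset Q(z,\rho-1)$.
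\end{proof}

\section{Proofs of the main results}
\label{sec: proofs}

\subsection{Proofs of Theorems~\ref{thm: main} and~\ref{thm: finite}: unbounded and macroscopic components}

\begin{proof}[Proof of Theorem~\ref{thm: finite}]
By Lemma~\ref{lem: lifting}, the arm given by Proposition~\ref{prop: arms} yields a path in $f^{-1}(0)$ that starts in $Q(z,\rho)$. Its diameter is at least $L-2$, which exceeds $R/(100J)$ if $\rho_0$ is large enough. We take $c=\min(b/2,1/(100J))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
We may assume that $a\leq1$. By stationarity and Fernique's theorem, there exists $\Lambda$ such that the restriction of $f$ to $Q(0,3R)$ is $(\Lambda,a)$-admissible for every $R\geq3$. The constants $\delta$, $\eta$ and $\omega$ do not depend on $R$. So the notion of open vertex makes sense on the whole of $\omega\Z^n$, and the law of the set of $(\eta/2)$-open vertices is invariant under $\Z^n$.

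Fix $\rho\geq\rho_0$. By Proposition~\ref{prop: arms} and this invariance, for all $R\geq\rho$, with probability at least $1-\exp(-\rho^{b/2})$ there is an $(\eta/2)$-open lattice path which starts in $Q(0,\rho-1)$ and whose endpoints are at distance at least $\lfloor R/(50J)\rfloor$. These events decrease with $R$. By K\H{o}nig's lemma, on their intersection there is an infinite $(\eta/2)$-open lattice path starting in $Q(0,\rho-1)$.

Let $\epsilon=\eta/2$. For every $g\in\cC^2(\R^n,\R^r)$ such that $\Norm{g}_{\cC^1}\leq\epsilon$, this path is $\eta$-open for $f+g$. By Lemma~\ref{lem: lifting}, the zero set of $f+g$ contains an unbounded path starting in $Q(0,\rho)$. Taking $g=0$ gives the second claim, with $c=b/2$. Letting $\rho\to+\infty$ gives the first one.
\end{proof}

\subsection{Proofs of Corollaries~\ref{cor: volume} and~\ref{cor: sphere}: volumes and spherical models}

\begin{proof}[Proof of Corollary~\ref{cor: volume}]
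Let $\nu_\infty$ be the volume measure of $Z_\infty$. It is a stationary random measure, and it is ergodic because the covariance of $f$ tends to $0$ at infinity. Since $f$ is $\cC^2$ and $1$-non-degenerate, the volume of $Z\cap[0,1]^n$ has a finite second moment by~\cite[Thm.~1.6]{AL}. Hence so does $\nu_\infty([0,1]^n)$. Almost surely, $Z_\infty$ is a non-empty open subset of the manifold $Z$, so $\nu_\infty\neq0$. Therefore $\gamma_\infty=\E\,\nu_\infty([0,1]^n)$ is positive and finite. We conclude by the multiparameter ergodic theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: sphere}]
We normalize the coordinates of the field on $\Sph^n$ to have unit variance. Let $R=\lambda/(10n)$, and let $f$ be this field read in the chart
\[
x\longmapsto\frac{(1,x/\lambda)}{\Norm{(1,x/\lambda)}},\qquad x\in Q(0,3R).
\]
This chart multiplies distances by a factor comparable to $1/\lambda$, and its image has diameter less than $\pi/2$. Let us check that $f$ is admissible, with constants independent of $\lambda$.

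Along a great circle, each coordinate is a stationary process with some covariance $k(t)$. In the Kostlan model $k(t)=\cos^dt$. For spherical harmonics, $k$ is a trigonometric polynomial of degree $\lambda$ bounded by $1$. In both cases $k^{(2j)}(0)=O(\lambda^{2j})$ for each $j$. By polarization, every derivative of $f$ has bounded variance, and (A1) follows from the Sobolev embedding. By rotation invariance, the value and the gradient of a coordinate at a point are independent. The variance of the gradient is $d\Id$ in the first model and $\frac1n\lambda(\lambda+n-1)\Id$ in the second one, which gives (A2). Finally, for $0\leq t\leq\pi/2$, we have $\cos^dt\leq e^{-\lambda^2t^2/2}$ in the first model, and $\abs{k(t)}\leq C(1+\lambda t)^{-(n-1)/2}$ in the second one~\cite[Thm.~7.32.2]{Sze}. This gives (A3).

Theorem~\ref{thm: finite}, applied with $\rho/(10n)$ in place of $\rho$, proves the first claim at one point $p$, after adjusting $c$ and $C$. By rotation invariance it holds at every point.

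For the second claim, fix $\rho\geq C$ such that $\exp(-\rho^c)\leq1/2$, and let $\lambda$ be large. With probability at least $1/2$, the set $Z_\lambda^*$ meets the image of $Q(0,2\rho)$. By (A1) and Lemma~\ref{lem: Bulinskaya} with $k=1$, there exist $T,t>0$ independent of $\lambda$ such that, with probability at least $3/4$, we have $\Norm{f}_{\cC^2(Q(0,2\rho+1))}\leq T$ and no site of $Q(0,2\rho+1)$ is $t$-singular. If both events occur, the implicit function theorem shows that the part of $Z_\lambda^*$ in the image of $Q(0,2\rho+1)$ has volume at least $c'\lambda^{r-n}$, where $c'>0$ does not depend on $\lambda$. This image has volume $O(\lambda^{-n})$. By rotation invariance, we obtain $\E\Vol_{n-r}(Z_\lambda^*)\geq c''\lambda^r$. On the other hand, $\E\Vol_{n-r}(Z_\lambda)=O(\lambda^r)$ by the Kac--Rice formula. Decreasing $c$ only enlarges $Z_\lambda^*$, so both claims hold with the same constants.
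\end{proof}

\end{document}
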